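\documentclass{amsart}

\usepackage{amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Frob}{\mathrm{Fr}}
\newcommand{\Sht}{\mathrm{Sht}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}

\title[Infinite generation without regular functions]
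{Infinite generation of abelian fundamental groups of surfaces without regular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F35; Secondary: 14G17, 11G09, 14C20}
\keywords{\'Etale fundamental groups; wild ramification; shtukas; Hasse invariants}

\begin{document}

\begin{abstract}
In characteristic $p > 0$, a non-constant regular function on a smooth variety
gives infinitely many Artin-Schreier covers,
so the \'etale fundamental group is not topologically finitely generated.
We show that functions are not the only obstruction to finite generation.
For every $p$, we construct a smooth quasi-projective surface over $\overline{\F}_{p}$
with only constant regular functions
whose fundamental group has $\Z_{p}^{\mathbb{N}}$ as a quotient.
It is the complement of a Hasse divisor in a projective surface of shtukas.
The proof uses the semi-definiteness of the intersection pairing on this divisor,
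an Igusa tower, and a count of points in Hecke orbits.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
\label{sec:intro}

By a theorem of Grothendieck \cite[Expos\'e X, Th\'eor\`eme 2.9]{SGA1},
a connected proper variety over an algebraically closed field
has a topologically finitely generated \'etale fundamental group.
Properness is unnecessary in characteristic zero.
In characteristic $p$ it cannot be dropped:
a non-constant regular function on a smooth variety
pulls the Artin-Schreier covers of the affine line back to infinitely many distinct covers.
This raises the following question.

\begin{Ques} \label{ques}
Let $U$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $p > 0$.
Assume that $\Gamma(U, \Order_{U}) = k$.
\begin{enumerate}
\item \label{ques:fg}
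Is $\pi_{1}(U)$ topologically finitely generated?
\item \label{ques:h1}
Is $H^{1}(U, \Z / p \Z)$ at least finite?
\end{enumerate}
\end{Ques}

We do not know a printed source for the question in this generality,
but several cases of it are known, all with a positive answer.
A curve satisfying the assumption is proper.
If $U$ is the complement of a subset of codimension at least two in a normal projective variety,
then \eqref{ques:fg} holds by a Lefschetz theorem
(see Esnault-Srinivas \cite{ES16} and Bost's appendix to their paper).
If $U$ is a surface whose boundary has a negative definite intersection matrix,
then \eqref{ques:h1} follows from the local finiteness theorem
of Hartshorne-Speiser \cite{HS77} and Suzuki \cite{Suz22};
we recall the deduction in Proposition \ref{prop:definite}.

In this paper, we show that the answer to both parts is negative, in every positive characteristic.

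\begin{Thm} \label{main}
Let $k$ be an algebraically closed field of characteristic $p > 0$.
There exists a smooth connected quasi-projective surface $U$ over $k$ with the following properties.
\begin{enumerate}
\item \label{main:functions}
$\Gamma(U, \Order_{U}) = k$.
\item \label{main:character}
There is a continuous homomorphism $\pi_{1}(U) \to \F_{p}[[t]]^{\times}$ with open image.
\end{enumerate}
\end{Thm}

The pro-$p$ part of an open subgroup of $\F_{p}[[t]]^{\times}$ is isomorphic to $\Z_{p}^{\mathbb{N}}$.
Hence $\Z_{p}^{\mathbb{N}}$ is a quotient of $\pi_{1}(U)$, and $H^{1}(U, \Z / p \Z)$ is infinite.
Products of $U$ with projective spaces give examples in every dimension $\ge 2$.

The theorem has a consequence for geometric class field theory.
Every connected abelian \'etale cover of a smooth curve is the pullback of an isogeny
along a morphism to a commutative algebraic group (\cite[Chapitre VI]{Ser59}).
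On the surface $U$, only finitely many of the infinitely many $\Z / p \Z$-covers arise in this way
(Proposition \ref{prop:isogeny}).

It suffices to treat $k = \overline{\F}_{p}$,
since both properties survive an extension of the algebraically closed base field.
We start from a projective surface parametrizing quaternionic shtukas with a fixed zero and a fixed pole.
It carries two Hasse divisors $Y_{0}$ and $Y_{\infty}$, and we remove only $Y_{0}$.
Over the complement, the unit root part of the shtuka at its zero gives the character in \eqref{main:character}.
The main work is to prove \eqref{main:functions}.
The intersection pairing on $Y_{0}$ is negative semi-definite,
so a non-constant function would define a fibration for which $Y_{\infty}$ has horizontal components.
The fibers would have infinite monodromy at an auxiliary place.
This forces the Hecke translates of a point of $Y_{\infty}$ into so few fibers
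that $Y_{\infty}$ could not be finite over the base.

Several ingredients have classical models.
Our Hasse divisors are analogues of the partial Hasse divisors of Hilbert modular varieties,
studied by Goren \cite{Gor01}.
For a Hilbert modular surface at a split prime, the corresponding character has values in $\Z_{p}^{\times}$,
which is topologically finitely generated; this is why we work with function fields.
The openness in \eqref{main:character} is proved by Igusa's method
(\cite{Igu68}, \cite[Section 4.3]{Kat73}; see also Gross \cite{Gro79}).
The link between finite monodromy and constancy of isogeny type goes back to Oort \cite{Oor74},
and Hecke orbits were used to constrain subvarieties by Chai \cite{Cha95}.
Curves of self-intersection zero on surfaces over $\overline{\F}_{p}$ with no moving multiple
were constructed by Totaro \cite{Tot09}, in a different way.

Section \ref{sec:prelim} recalls what we need about shtukas and defines the projective surface.
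Section \ref{sec:hasse} studies the Hasse divisors,
and Section \ref{sec:igusa} proves Theorem \ref{main} \eqref{main:character}.
Sections \ref{sec:const1} and \ref{sec:const2} prove Theorem \ref{main} \eqref{main:functions}.
Section \ref{sec:compl} contains the two complements mentioned above.

\begin{Notation}
Until Section \ref{sec:compl}, we set $k = \overline{\F}_{p}$.
Let $C$ be the projective line over $\F_{p}$, with function field $F = \F_{p}(t)$.
For a place $v$ of $F$, let $F_{v}$ be the completion, $\Order_{v}$ its ring of integers
and $\varpi_{v}$ a uniformizer, with $\varpi_{0} = t$ and $\varpi_{\infty} = t^{-1}$.

Fix a set $R$ of four places different from $0$ and $\infty$.
Let $\Delta$ be the quaternion algebra over $F$ ramified exactly at $R$,
and let $\D$ be a sheaf of maximal $\Order_{C}$-orders in $\Delta$.
For $v \notin R$, fix an isomorphism $\D \otimes \Order_{v} \cong \Mat_{2}(\Order_{v})$
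and let $\epsilon_{v}$ be the idempotent $\mathrm{diag}(1, 0)$.

For an $\F_{p}$-scheme $S$, let $\Frob$ be its absolute Frobenius,
and let $\tau$ denote pullback along $\mathrm{id} \times \Frob$ on $C \times S$
or on its completions.
On rings such as $k(t)$ or $k[[t]]$, we write $\sigma$ for the map
that raises coefficients to the $p$-th power and fixes $t$.
A map $\tau M \to M$ is identified with a $\sigma$-linear endomorphism of $M$.
\end{Notation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}
\label{sec:prelim}

By a \emph{shtuka} over an $\F_{p}$-scheme $S$, we mean a pair $(\E, \varphi)$ of the following kind.
The sheaf $\E$ is a locally free right $\D \boxtimes \Order_{S}$-module of rank one on $C \times S$.
The map $\varphi \colon \tau \E \to \E$ is a $\D$-linear isomorphism
over $(C \setminus \{0, \infty\}) \times S$.
Across $0 \times S$, the map $\varphi$ is required to extend to an injection
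whose cokernel is a vector bundle of rank two on $0 \times S$.
Across $\infty \times S$, the same is required of $\varphi^{-1}$.
These are the $\D$-shtukas of rank one of \cite[Chapitre I]{Laf97}
with constant zero $0$ and constant pole $\infty$.

The \emph{degree} of a shtuka is the degree of the vector bundle $\E$ on the fibers of $C \times S \to S$.
It is locally constant on $S$.
For a finite subscheme $I \subset C \setminus \{0, \infty\}$,
a \emph{level $I$ structure} is a $\varphi$-invariant generator
of the $\D \boxtimes \Order_{S}$-module $\E|_{I \times S}$.
We use the following facts about the moduli of shtukas.

\begin{Thm}[Lafforgue, Lau] \label{thm:moduli}
Let $\Sht^{\delta}$ be the stack of shtukas of degree $\delta$,
and let $\Sht^{\delta}_{I}$ be the stack of such shtukas with a level $I$ structure.
\begin{enumerate}
\item \label{moduli:smooth}
$\Sht^{\delta}$ is a smooth Deligne-Mumford stack over $\F_{p}$ of pure dimension two,
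and $\Sht^{\delta}_{I} \to \Sht^{\delta}$ is finite, \'etale and surjective.
\item \label{moduli:proper}
$\Sht^{\delta}$ is proper over $\F_{p}$.
\end{enumerate}
\end{Thm}

Statement \eqref{moduli:smooth} is in \cite[Chapitre I, Sections 2 and 3]{Laf97}.
Statement \eqref{moduli:proper} is \cite[Theorem A]{Lau07}.
For a quaternion algebra, one zero and one pole, the criterion given there asks that
the local invariants of $\Delta$, taken in $[0, 1)$, have sum greater than $1$.
For us the sum is $2$.

Let $(\E, \varphi)$ be a shtuka over $S$.
For $v \notin R$, let $N_{v}$ be the image of $\epsilon_{v}$
on the completion of $\E$ along $v \times S$.
It is locally free of rank two over $\Order_{v} \mathbin{\widehat{\otimes}} \Order_{S}$,
and it determines that completion by Morita equivalence.

For $w \notin R \cup \{0, \infty\}$, the map $\varphi \colon \tau N_{w} \to N_{w}$ is an isomorphism.
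By \cite[Proposition 4.1.1]{Kat73}, the $\varphi$-invariants of the sheaves $N_{w} / \varpi_{w}^{m} N_{w}$
form a lisse $\Order_{w}$-sheaf $T_{w}$ of rank two on $S$, from which $N_{w}$ is recovered by extension of scalars.
(We only need this for normal $S$.)

At the two remaining places, set $M_{0} = N_{0}$,
and let $M_{\infty}$ be the dual of $N_{\infty}$,
with the transpose of $\varphi^{-1}$ as its map $\varphi$.
Then, for $v = 0, \infty$, we have a locally free $\Order_{S}[[\varpi_{v}]]$-module $M_{v}$ of rank two
and an injection $\varphi \colon \tau M_{v} \to M_{v}$
whose cokernel is killed by $\varpi_{v}$ and is a line bundle on $S$.

\begin{Lem} \label{lem:dichotomy}
Let $\Omega$ be an algebraically closed field of characteristic $p$.
Let $M$ be a free $\Omega[[\varpi]]$-module of rank two
with a $\sigma$-linear injection $\varphi$ such that $M / \varphi M$ has length one.
\begin{enumerate}
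\item \label{dich:ss}
If $\varphi$ is nilpotent modulo $\varpi$, then $\varphi^{2} M = \varpi M$.
\item \label{dich:ord}
Otherwise $M = M' \oplus M''$ with summands of rank one
such that $\varphi M' = M'$ and $\varphi M'' = \varpi M''$.
Moreover, $M'$ has a generator fixed by $\varphi$.
\end{enumerate}
\end{Lem}

\begin{proof}
In the first case, $\varphi^{2}$ vanishes on the two-dimensional space $M / \varpi M$.
Thus $\varphi^{2} M \subset \varpi M$, and both have colength two.
In the second case, take the limit of the Fitting decompositions of the modules $M / \varpi^{m} M$.
Both summands are non-zero, and the rest follows from the length of $M / \varphi M$ and Lang's theorem.
\end{proof}

We call a shtuka over $\Omega$ \emph{supersingular} or \emph{ordinary} at $v \in \{0, \infty\}$
according as $M_{v}$ is in Case \eqref{dich:ss} or \eqref{dich:ord}.

\begin{Prop} \label{prop:exists}
There is a shtuka over $k$ that is supersingular at both $0$ and $\infty$.
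\end{Prop}

\begin{proof}
Let $\Pi$ be the linear endomorphism of $W = k(t)^{2}$ given by $\Pi e_{1} = e_{2}$ and $\Pi e_{2} = t e_{1}$,
and set $\varphi = \Pi \sigma$.
The map $\Pi$ and the maps $\mathrm{diag}(a, a^{p})$ for $a \in \F_{p^{2}}$ commute with $\varphi$.
They generate the cyclic algebra $H$ over $F$ attached to $\F_{p^{2}}(t) / F$ and $t$,
which is ramified exactly at $0$ and $\infty$.
Let $B$ be the quaternion algebra ramified exactly at $R \cup \{0, \infty\}$.
Comparing local invariants, we have $\Delta^{\mathrm{op}} \otimes_{F} B \cong \Mat_{2}(H)$.
Hence $V = W \oplus W$ has a $k(t)$-linear right action of $\Delta$ commuting with $\varphi$.

We choose a lattice in the completion $V_{v}$ of $V$ along $v$, for every place $v$.
If $v \ne 0, \infty$, then $\varphi$ is bijective on the standard lattice of $V_{v}$.
Therefore $V_{v}^{\varphi}$ has dimension four over $F_{v}$ and spans $V_{v}$.
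It is a free $\Delta \otimes F_{v}$-module of rank one.
Choose a free $\D \otimes \Order_{v}$-lattice in it and take its span.
For almost all $v$, the standard lattice is stable under $\D$ and hence is of this form,
and we choose that one.

Let $v = 0$ or $\infty$.
The operator $t^{-1} \varphi^{2} = \sigma^{2}$ is bijective on the standard lattice
and commutes with $\epsilon_{v}$.
So the image $P$ of that lattice in $V_{v} \epsilon_{v}$ satisfies $\varphi^{2} P = t P$.
Set $N_{0} = P + \varphi P$ if $v = 0$ and $N_{\infty} = P + \varphi^{-1} P$ if $v = \infty$.
Then
\[
N_{0} \supset \varphi N_{0} \supset \varphi^{2} N_{0} = t N_{0},
\qquad
N_{\infty} \supset \varphi^{-1} N_{\infty} \supset \varphi^{-2} N_{\infty} = t^{-1} N_{\infty}.
\]
In each chain the two steps have equal length, hence length one.
Take the lattices in $V_{0}$ and $V_{\infty}$ corresponding to these by Morita equivalence.
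The chosen lattices define a vector bundle $\E$ on $C_{k}$, and $(\E, \varphi)$ is the required shtuka.
\end{proof}

Let $\delta$ be the degree of this shtuka.
Since $\Sht^{\delta}$ is of finite type, we can choose $I$ of such large degree that
$\mathcal{E}nd(\E)(- I)$ has no non-zero global section
for any geometric point $(\E, \varphi)$ of $\Sht^{\delta}$.
Then shtukas with level $I$ structure have no non-trivial automorphisms.
So $\Sht^{\delta}_{I}$ is a smooth proper algebraic space of dimension two,
and hence a projective scheme (\cite[Chapter V, Section 4]{Knu71}).
We fix $I$ and set
\[
X = \Sht^{\delta}_{I} \otimes_{\F_{p}} k.
\]
This is a smooth projective surface, possibly disconnected.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hasse divisors}
\label{sec:hasse}

Consider the universal shtuka on $X$, and let $v \in \{0, \infty\}$.
Set $\overline{M}_{v} = M_{v} / \varpi_{v} M_{v}$.
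The map $\overline{\varphi} \colon \Frob^{\ast} \overline{M}_{v} \to \overline{M}_{v}$
has a line bundle as cokernel.
So its kernel and its image are line subbundles.
Let $L_{v}$ be the image.
The restriction of $\overline{\varphi}$ to $\Frob^{\ast} L_{v}$ is a section
\[
h_{v} \in \Gamma(X, L_{v}^{\otimes (1 - p)}).
\]
Let $Y_{v} \subset X$ be its zero scheme.
Its points are exactly those at which the shtuka is supersingular at $v$.
Set $\Sigma = Y_{0} \cap Y_{\infty}$.

\begin{Prop} \label{prop:hasse}
\leavevmode
\begin{enumerate}
\item \label{hasse:torsion}
The line bundle $L_{v}^{\otimes (p^{2} - 1)}$ is trivial on $Y_{v}$.
\item \label{hasse:finite}
The set $\Sigma$ is finite and non-empty.
\end{enumerate}
\end{Prop}

\begin{proof}
\eqref{hasse:torsion}
The map $\varpi_{v}^{-1} \det \varphi$ is an isomorphism from $\tau \det M_{v}$ to $\det M_{v}$.
Hence $(\det \overline{M}_{v})^{\otimes (p - 1)}$ is trivial.
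On $Y_{v}$, the subbundle $\Frob^{\ast} L_{v}$ lies in the kernel of $\overline{\varphi}$ and so equals it.
Thus $\Frob^{\ast}(\overline{M}_{v} / L_{v}) \cong L_{v}$ on $Y_{v}$, that is,
$L_{v}^{\otimes (p + 1)} \cong (\det \overline{M}_{v})^{\otimes p}$.

\eqref{hasse:finite}
The set is non-empty by Proposition \ref{prop:exists}.
Let $(\E, \varphi)$ correspond to a point of $\Sigma(k)$.
By Lemma \ref{lem:dichotomy}, we have $\varphi^{2} N_{v} = t N_{v}$ for both $v = 0$ and $v = \infty$.
Hence $t^{-1} \varphi^{2} \colon \tau^{2} \E \to \E$ is an isomorphism on all of $C_{k}$.
It commutes with $\varphi$.
Choose $r \ge 1$ with $t^{r} = 1$ on $I$.
Then $t^{- r} \varphi^{2 r}$ also respects the level structure.
So the point is fixed by $\Frob^{2 r}$ and lies in the finite set $\Sht^{\delta}_{I}(\F_{p^{2 r}})$.
\end{proof}

Let $X^{\circ}$ be any connected component of $X$ that meets $\Sigma$.
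Neither $h_{0}$ nor $h_{\infty}$ vanishes identically on $X^{\circ}$,
since otherwise $\Sigma$ would contain a curve.
So $Y_{0}$ and $Y_{\infty}$ restrict to non-zero effective divisors on $X^{\circ}$ with no common component.
We keep the same notation for the restrictions and set
\[
U = X^{\circ} \setminus Y_{0}.
\]
We will prove Theorem \ref{main} for every such $U$.

\begin{Prop} \label{prop:fibration}
Let $f$ be a non-constant regular function on $U$.
Then $f$ extends to a morphism $X^{\circ} \to \Proj^{1}_{k}$.
This morphism is constant on an irreducible curve $Z \subset X^{\circ}$ if and only if $Z \cdot Y_{0} = 0$.
\end{Prop}

\begin{proof}
By Proposition \ref{prop:hasse} \eqref{hasse:torsion},
every component of $Y_{0}$ has intersection number zero with $Y_{0}$.
In particular $Y_{0}^{2} = 0$.
By the Hodge index theorem, the intersection pairing is negative semi-definite
on the orthogonal complement of $Y_{0}$,
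and its isotropic vectors there are the numerical multiples of $Y_{0}$.

Let $A$ and $P$ be the divisors of zeros and poles of $f$.
Then $P$ is non-zero and supported on $Y_{0}$, so $P \cdot Y_{0} = 0$.
On the other hand, $P^{2} = A \cdot P \ge 0$.
Therefore $A \cdot P = 0$, and $P$ is numerically a positive multiple of $Y_{0}$.
The first fact shows that $A$ and $P$ are disjoint, so $f$ extends.
The second gives the criterion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Igusa character}
\label{sec:igusa}

For $m \ge 1$, the fixed points of $\varphi$ in the vector bundle $M_{0} / t^{m} M_{0}$
form an affine \'etale scheme over $U$.
By Lemma \ref{lem:dichotomy} \eqref{dich:ord},
each geometric fiber is a free $\F_{p}[t] / (t^{m})$-module of rank one.
As the number of points in the fibers is constant, this scheme is finite over $U$.
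In the limit we obtain a continuous character
\[
\chi \colon \pi_{1}(U) \to \F_{p}[[t]]^{\times}.
\]

\begin{Prop} \label{prop:igusa}
The image of $\chi$ is open.
\end{Prop}

\begin{proof}
Choose a morphism $\Spec k[[u]] \to X^{\circ}$
sending the closed point to $Y_{0}$ and the generic point to $U$.
Set $K = k((u))$.
Let $\Omega$ be an algebraic closure of $K$, with valuation $\ord$ normalized by $\ord(u) = 1$.
Let $M$ be the pullback of $M_{0}$, a free $k[[u, t]]$-module of rank two.
Modulo $(u, t)$, the map $\varphi$ is non-zero and nilpotent.
Hence $M$ has a basis of the form $e_{1}$, $e_{2} = \varphi e_{1}$.
Write
\[
\varphi e_{2} = a e_{2} + b e_{1},
\qquad
a = \sum_{i \ge 0} a_{i} t^{i},
\quad
b = \sum_{i \ge 0} b_{i} t^{i},
\]
with $a_{i}, b_{i} \in k[[u]]$.
Since $\det \varphi = - b$ is $t$ times a unit, $b_{0} = 0$ and $b_{1}$ is a unit.
The section $h_{0}$ pulls back to $a_{0}$, so $\mu = \ord(a_{0})$ is a positive integer.

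Consider the $\Omega[[t]]$-linear maps $\lambda \colon M \otimes \Omega[[t]] \to \Omega[[t]]$
with $\lambda \varphi = \sigma \lambda$.
In the notation of Lemma \ref{lem:dichotomy} \eqref{dich:ord}, they kill $M''$.
So they form a free $\F_{p}[[t]]$-module of rank one, on which $\Aut(\Omega / K)$ acts through $\chi^{-1}$.
Let $\lambda$ be a generator, and set $y = \lambda(e_{1}) = \sum_{n} y_{n} t^{n}$.
Then $\lambda(e_{2}) = \sigma y$.
Since $\lambda$ is non-zero modulo $t$, we have $y_{0} \ne 0$.
The equation $\sigma^{2} y = a \, \sigma y + b y$ reads
\begin{equation} \label{eq:recursion}
y_{n}^{p^{2}} - a_{0} y_{n}^{p}
=
\sum_{i = 1}^{n} (a_{i} y_{n - i}^{p} + b_{i} y_{n - i})
\qquad (n \ge 0).
\end{equation}
We claim that
\begin{equation} \label{eq:valuation}
\ord(y_{n}) = \frac{\mu}{(p - 1) p^{2 n + 1}}.
\end{equation}
For $n = 0$, this follows from $y_{0}^{p^{2} - p} = a_{0}$.
Let $n \ge 1$ and assume the claim for smaller indices.
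On the right of \eqref{eq:recursion}, the term $b_{1} y_{n - 1}$ has strictly smaller valuation than all the others.
So the right-hand side has valuation $\ord(y_{n - 1}) \le \ord(y_{0})$.
If $\ord(y_{n}) \ge \ord(y_{0})$, the left-hand side would have valuation at least $p^{2} \ord(y_{0})$,
which is impossible.
Hence $\ord(y_{n}) < \ord(y_{0})$, and the left-hand side has valuation $p^{2} \ord(y_{n})$.
This proves \eqref{eq:valuation}.

Set $z_{n} = y_{n}^{p^{n + 1}}$.
Raising \eqref{eq:recursion} to the power $p^{n}$ gives
\[
z_{n}^{p} - a_{0}^{p^{n}} z_{n} \in K(z_{0}, \dots, z_{n - 1}).
\]
By induction, $z_{n}$ is separable over $K$.
Its valuation is $\mu / ((p - 1) p^{n})$, so it has at least $(p - 1) p^{n} / \mu$ conjugates.
An automorphism $g$ with $\chi(g) \equiv 1 \bmod t^{n + 1}$ fixes $y_{n}$ and hence $z_{n}$.
The group $(\F_{p}[t] / (t^{n + 1}))^{\times}$ has order $(p - 1) p^{n}$.
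Therefore the image of $\chi$ in it has index at most $\mu$, for every $n$.
The image of $\chi$ is closed, so it is open.
\end{proof}

This proves Theorem \ref{main} \eqref{main:character}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Constancy of regular functions I: monodromy and endomorphisms}
\label{sec:const1}

Call a place $w$ \emph{good} if it lies outside $R \cup \{0, \infty\}$ and outside $I$.
For a good place $w$, a point $z \in X(k)$ and $n \ge 1$,
let $S_{n}(z)$ be the set of lattices in $T_{w, z} \otimes F_{w}$ of the form
\[
\varpi_{w}^{n} \Order_{w} e_{1} \oplus \varpi_{w}^{- n} \Order_{w} e_{2},
\]
where $e_{1}, e_{2}$ is a basis of $T_{w, z}$.
The map $T' \mapsto \varpi_{w}^{n} T' / \varpi_{w}^{2 n} T_{w, z}$ identifies $S_{n}(z)$
with the projective line $\Proj(T_{w, z} / \varpi_{w}^{2 n} T_{w, z})$.
In particular, $\PGL(T_{w, z})$ acts on it.

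\begin{Prop} \label{prop:monodromy}
Let $Z$ be a smooth connected curve over $k$ with a morphism to $X$
whose image meets $Y_{\infty}$ but is not contained in it.
Let $z \in Z(k)$, and let $w$ be a good place.
Let $o_{n}$ be the number of orbits of $\pi_{1}(Z, z)$ on $S_{n}(z)$.
Then $o_{n} / \# S_{n}(z) \to 0$ as $n \to \infty$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:orbits} below,
it is enough to show that $\pi_{1}(Z, z)$ has infinite image in $\PGL(T_{w, z})$.
Suppose not.
After replacing $Z$ by a finite \'etale cover, we may assume that the image is trivial.
Choose $z_{1}, z_{2} \in Z(k)$, supersingular and ordinary at $\infty$, respectively.
The curve, the two points and the morphism to $\Sht^{\delta}_{I}$ descend to a finite field $\kappa = \F_{p^{r}}$.
The projective representation of $\pi_{1}(Z_{\kappa})$ given by $T_{w}$ factors through $\Gal(k / \kappa)$.
So the Frobenius elements at $z_{1}$ and $z_{2}$ are conjugate in $\PGL_{2}(F_{w})$.

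Let $V_{i}$ be the generic fiber of the shtuka at $z_{i}$, a $\kappa(t)$-vector space of dimension four.
The map $\pi_{i} = \varphi^{r}$ is a linear automorphism of $V_{i}$.
It commutes with $\varphi$, so its characteristic polynomial has coefficients in $F$.
Extend scalars to $k$ and complete along $w$.
There $\varphi^{r} = \pi_{i} \otimes \sigma^{r}$,
so $\pi_{i}$ acts on the $\varphi$-invariants $(T_{w, z_{i}} \otimes F_{w})^{\oplus 2}$
as the geometric Frobenius.
Hence the eigenvalues of $\pi_{i}$ in $\overline{F}$ have the form
$\xi_{i}, \xi_{i}, \eta_{i}, \eta_{i}$, and
\begin{equation} \label{eq:ratio}
\xi_{1} / \eta_{1} = (\xi_{2} / \eta_{2})^{\pm 1}.
\end{equation}
Now extend the valuation $\infty$ to $\overline{F}$ and apply Lemma \ref{lem:dichotomy} to $M_{\infty}$.
It shows that $\xi_{1}$ and $\eta_{1}$ have the same valuation,
while the valuations of $\xi_{2}$ and $\eta_{2}$ differ by $r$.
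This contradicts \eqref{eq:ratio}.
\end{proof}

\begin{Lem} \label{lem:orbits}
Let $G$ be an infinite subgroup of $\PGL_{2}(\Order_{w})$.
The number of its orbits on $\Proj^{1}(\Order_{w} / \varpi_{w}^{m})$,
divided by the cardinality of this set, tends to zero as $m \to \infty$.
\end{Lem}

\begin{proof}
Give $\Proj^{1}(\Order_{w})$ the limit of the uniform probability measures on these finite sets.
For $g \ne 1$ in $G$, the sets of points fixed by $g$ modulo $\varpi_{w}^{m}$ decrease with $m$.
Their intersection has at most two points, so their measures tend to zero.
Choose distinct elements $g_{1}, \dots, g_{s} \in G$, and apply this to each $g_{i}^{-1} g_{j}$ with $i \ne j$.
It follows that the proportion of points of $\Proj^{1}(\Order_{w} / \varpi_{w}^{m})$
whose orbit has fewer than $s$ elements tends to zero.
So the upper limit of the ratio in the statement is at most $1 / s$, and $s$ is arbitrary.
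\end{proof}

For $z \in X(k)$, let $V$ be the generic fiber of the corresponding shtuka.
Let $E_{z}$ be the $F$-algebra of $k(t)$-linear endomorphisms of $V$ that commute with $\varphi$ and $\Delta$.

\begin{Prop} \label{prop:endo}
If $z \in Y_{\infty} \setminus Y_{0}$, then $E_{z}$ is a separable field extension of $F$ of degree at most two.
In particular, there is a good place $w$ such that $E_{z} \otimes_{F} F_{w}$ is a field.
\end{Prop}

\begin{proof}
Conjugation by $\varphi$ is a $\sigma$-linear automorphism of $\End_{k(t)}(V)$,
and the fixed field of $\sigma$ is $F$.
So fixed elements that are independent over $F$ are independent over $k(t)$.
It follows that $E_{z} \otimes_{F} F_{v}$ acts faithfully on the completion of $V$ along any place $v$.
For $v \notin R$, it then acts faithfully on $N_{v}[1 / \varpi_{v}]$ by Morita equivalence.

We have $\varphi^{2} N_{\infty} = t N_{\infty}$.
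On a $\varphi$-stable line, $\varphi^{2}$ would shift lattices by an even power of $t$.
So $N_{\infty}[t]$ has no such line, and every non-zero element of $E_{z}$ is invertible.

At $0$, use the decomposition of Lemma \ref{lem:dichotomy} \eqref{dich:ord}.
The line $M'[1 / t]$ consists of the vectors whose orbit under $\varphi^{-1}$ is bounded,
so $E_{z}$ preserves it.
It acts there by scalars fixed by $\sigma$.
This gives an $F$-algebra homomorphism $E_{z} \to \F_{p}((t))$,
which is injective as $E_{z}$ is a division algebra.
Hence $E_{z}$ is a field, separable over $F$.

For a good place $v$, the algebra $E_{z} \otimes_{F} F_{v}$ is a commutative subalgebra of
$\End(T_{v, z} \otimes F_{v}) \cong \Mat_{2}(F_{v})$.
So $[E_{z} : F] \le 2$.
The last statement follows from the Chebotarev density theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

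\section{Constancy of regular functions II: Hecke correspondences}
\label{sec:const2}

Let $w$ be a good place and $n \ge 1$.
The sets $S_{n}(z)$ are the fibers of a finite \'etale cover $\alpha \colon X_{n} \to X$.
Let $\E$ be the pullback of the universal shtuka to $X_{n}$, and let $T'$ be the tautological lattice.
By Morita equivalence, $T'$ defines a $\D$-submodule
\[
\E(- n w) \subset \E' \subset \E(n w)
\]
whose sheaf $T_{w}$ is $T'$.
With the same $\varphi$ and the same level structure, $\E'$ is a shtuka.
It has degree $\delta$, because $T'$ and $T_{w}$ have the same volume.
So it defines a second morphism $\beta \colon X_{n} \to X$.
Exchanging $\E$ and $\E'$ is an involution of $X_{n}$ that exchanges $\alpha$ and $\beta$.
Hence $\beta$ is also finite \'etale.
Since $\E$ and $\E'$ agree near $0$ and $\infty$, we have equalities of closed subschemes
\begin{equation} \label{eq:invariance}
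\alpha^{-1}(Y_{0}) = \beta^{-1}(Y_{0}),
\qquad
\alpha^{-1}(Y_{\infty}) = \beta^{-1}(Y_{\infty}).
\end{equation}

\begin{Prop} \label{prop:distinct}
Let $z \in (Y_{\infty} \setminus Y_{0})(k)$, and assume that $E_{z} \otimes_{F} F_{w}$ is a field.
Then every fiber of $\beta \colon S_{n}(z) \to X(k)$ has at most $p^{2}$ elements.
\end{Prop}

\begin{proof}
Suppose that $T', T'' \in S_{n}(z)$ have the same image.
An isomorphism between the two modified shtukas is an element $\gamma \in E_{z}^{\times}$
that satisfies $\gamma T' = T''$ and preserves $\E$ away from $w$.
The determinant of $\gamma$ on $T_{w, z} \otimes F_{w}$ is a unit, since $T'$ and $T''$ have the same volume.
As $E_{z} \otimes_{F} F_{w}$ is a field, $\gamma$ is integral over $\Order_{w}$.
Hence the characteristic polynomial of $\gamma$ on $V$, whose coefficients lie in $F$, is integral at every place.
So $\gamma$ is algebraic over $\F_{p}$.
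The field $E_{z}$ has at most $p^{2}$ such elements, and $T''$ is determined by $T'$ and $\gamma$.
\end{proof}

\begin{Prop} \label{prop:constant}
We have $\Gamma(U, \Order_{U}) = k$.
\end{Prop}

\begin{proof}
Let $X'$ be the union of those connected components of $X$ that meet $\Sigma$
and have a non-constant regular function on the complement of $Y_{0}$.
We must show that $X'$ is empty. Suppose not.

For a finite \'etale surjection of smooth connected varieties,
the source has a non-constant regular function if and only if the target does,
as one sees from characteristic polynomials.
Together with \eqref{eq:invariance}, this shows that
$\alpha^{-1}(X') = \beta^{-1}(X')$ for all good $w$ and all $n$.

Apply Proposition \ref{prop:fibration} to each component of $X'$.
We obtain a morphism $f \colon X' \to \Proj^{1}_{k}$, non-constant on each component,
that contracts exactly the irreducible curves having intersection number zero with $Y_{0}$.
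Let $Y'$ be the union of the irreducible components of $Y_{\infty} \cap X'$ that meet $Y_{0}$.
It is non-empty.
Each of its components has positive intersection number with $Y_{0}$, since $\Sigma$ is finite.
Hence $f|_{Y'}$ is finite.
Let $d$ bound the number of points in its fibers.
By \eqref{eq:invariance}, we have $\alpha^{-1}(Y') = \beta^{-1}(Y')$:
both are the union of the irreducible components of $\alpha^{-1}(Y_{\infty} \cap X')$ that meet $\alpha^{-1}(Y_{0})$.

Only finitely many fibers of $f$ contain a component of $Y_{\infty}$.
So we can choose $z \in Y'(k)$ outside $Y_{0}$ and outside these fibers.
Let $Z$ be the normalization of an irreducible component through $z$ of the fiber of $f$,
and lift $z$ to $Z$.
Choose $w$ as in Proposition \ref{prop:endo}.

The connected components $Z'$ of $Z \times_{X, \alpha} X_{n}$
correspond to the orbits of $\pi_{1}(Z, z)$ on $S_{n}(z)$.
Let $o_{n}$ be their number.
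The divisor $Y_{0}$ has degree zero on $Z$.
By \eqref{eq:invariance}, the divisor $\beta^{\ast} Y_{0} = \alpha^{\ast} Y_{0}$ has degree zero on each $Z'$.
So $f \circ \beta$ is constant on each $Z'$,
and it takes at most $o_{n}$ values on $S_{n}(z)$.

On the other hand, $\beta$ maps $S_{n}(z)$ into $Y'$.
By Proposition \ref{prop:distinct}, each value of $f \circ \beta$ is taken at most $p^{2} d$ times on $S_{n}(z)$.
Therefore
\[
\# S_{n}(z) \le p^{2} d \, o_{n}
\]
for all $n \ge 1$.
The image of $Z$ meets $Y_{\infty}$ at $z$ and is not contained in $Y_{\infty}$,
so this contradicts Proposition \ref{prop:monodromy}.
\end{proof}

This proves Theorem \ref{main} \eqref{main:functions} and completes the proof of the theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Complements}
\label{sec:compl}

In this section, $k$ is any algebraically closed field of characteristic $p > 0$,
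$X$ is any smooth connected projective surface over $k$,
and $j \colon U \hookrightarrow X$ is the complement of a strict normal crossing divisor $Y$.
The first complement, a consequence of known results, shows that
the boundary of any surface as in Theorem \ref{main}
must have a negative semi-definite and degenerate intersection matrix.

\begin{Prop} \label{prop:definite}
If $\Gamma(U, \Order_{U}) = k$, then the intersection matrix of $Y$ is negative semi-definite.
If this matrix is negative definite, then $H^{1}(U, \Z / p \Z)$ is finite.
\end{Prop}

\begin{proof}
If a divisor supported on $Y$ has positive self-intersection, then it or its negative is big.
Sections of its multiples then give non-constant functions on $U$.

Assume that the matrix is negative definite.
In the exact sequence
\[
0 \to H^{1}(X, \Z / p \Z) \to H^{1}(U, \Z / p \Z) \to \Gamma(Y, R^{1} j_{\ast} \Z / p \Z),
\]
the first group is finite.
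The sheaf $R^{1} j_{\ast} \Z / p \Z$ is the cokernel of $\Frob - 1$ on $j_{\ast} \Order_{U} / \Order_{X}$,
so it depends only on the completion of $X$ along $Y$.
By \cite[Corollary 6.12]{Art70}, each connected component of $Y$
contracts to a point of a normal algebraic space.
It is therefore the reduced closed fiber of a resolution of a two-dimensional complete normal local ring
of characteristic $p$ with residue field $k$.
For such a resolution, the group of sections of $R^{1} j_{\ast} \Z / p \Z$ over the closed fiber is finite
by \cite[Section 3]{Suz22}.
\end{proof}

\begin{Prop} \label{prop:isogeny}
Assume that $\Gamma(U, \Order_{U}) = k$.
Let $g \colon U \to G$ be a morphism to a smooth connected commutative algebraic group,
and let $G'$ be a commutative extension of $G$ by $\Z / p \Z$.
Then the $\Z / p \Z$-cover $g^{\ast} G'$ of $U$ extends to an \'etale cover of $X$.
In particular, only finitely many classes in $H^{1}(U, \Z / p \Z)$ arise in this way.
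\end{Prop}

\begin{proof}
The group $G$ has a largest anti-affine subgroup $G_{\mathrm{ant}}$.
The quotient $G / G_{\mathrm{ant}}$ is affine,
and $G_{\mathrm{ant}}$ is a semi-abelian variety because $p > 0$
(\cite[Introduction and Proposition 2.2]{Bri09}).
The morphism $U \to G / G_{\mathrm{ant}}$ is constant.
A translation of $G$ does not change the class of the torsor $G'$,
so we may assume that $G$ is semi-abelian.
Let $A$ be its abelian quotient.
Multiplication by $p$ is an isogeny of $G$ and of $A$,
and $G[p] \to A[p]$ is surjective with connected kernel.
Hence
\[
\Ext^{1}(G, \Z / p \Z)
\cong
\Hom(G[p], \Z / p \Z)
\cong
\Hom(A[p], \Z / p \Z)
\cong
\Ext^{1}(A, \Z / p \Z).
\]
Thus $G'$ comes from $A$.
The morphism $U \to A$ extends to the smooth variety $X$, and so does the cover.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
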